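\documentclass[11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exm}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\dd}{\mathfrak d}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The convex ring problem for Riesz condensers and $\alpha$-Green kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the potential of a condenser in $\R^n$, $n\geqslant2$, relative to the $\alpha$-Riesz kernel $|x-y|^{\alpha-n}$, when one plate is a convex body and the other is the complement of a convex domain~$D$. For $\alpha=2$ the superlevel sets of this potential, and those of the Green function of~$D$, are convex by theorems of Gabriel and Lewis. We prove that neither theorem extends to any $\alpha\in(0,2)$, which answers the convex ring problem for the fractional Laplacian in the negative. Counterexamples exist for each $\alpha$ in all large dimensions, and in each dimension for $\alpha$ close to~$2$. In contrast, the theorems of Caffarelli--Friedman and Cardaliaguet--Tahraoui extend to all $\alpha$ and~$n$: the $\alpha$-harmonic radius of a convex domain is concave, and the $\alpha$-Robin function of a bounded convex domain has exactly one critical point, which is nondegenerate.
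\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the shape of the equipotential surfaces of a condenser $\mathbf A=(K,D^c)$ in $\R^n$, $n\geqslant2$, relative to the $\alpha$-Riesz kernel, where $K$ is a convex body lying in a convex domain~$D$. The potential of $\mathbf A$ equals $1$ on~$K$, vanishes off~$D$, and solves $(-\Delta)^{\alpha/2}u=0$ in the ring $D\setminus K$. For $\alpha=2$ its superlevel sets are convex. Whether this remains so for $\alpha<2$ is the convex ring problem for the fractional Laplacian, and as far as we know it has not been decided for any such~$\alpha$. The classical proofs break down because the equation at a point involves all the level sets at once.

We show that the answer is negative for every $\alpha\in(0,2)$, even if $K$ is a ball and $D$ is smooth and strictly convex. The potential at a point of a segment can be smaller than at both ends by an arbitrarily large factor. We also show that a closely related classical theorem, the concavity of the harmonic radius of a convex domain, does hold for all $\alpha$ and~$n$.

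Our starting point is the idea of Dragnev, Hardin, Saff and Zorii~\cite{DHSZ} to eliminate the plate $D^c$ by balayage. A Riesz problem for signed measures on $\mathbf A$ then becomes a problem for positive measures on $K$ relative to the $\alpha$-Green kernel of~$D$. They used this reduction to study the existence and the supports of minimizers. Here it turns both convexity questions into questions on the potential of a swept point mass, off the diagonal and on the diagonal respectively.

We treat that potential by writing it as an average over Brownian bridges that are inspected only on a random set of times. For a convex domain, the largest admissible amplitude of a bridge is a concave function of its endpoints, and this gives the positive result. For $\alpha<2$ the bridge may leave $D$ between two inspections, and this gives the counterexamples.

The next section fixes the notation and reviews earlier work. The problems are stated in Section~\ref{sec-pr}, which ends with a plan of the paper.

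\section{Notation and background. Earlier results}

\subsection{Riesz and Green kernels. Balayage.}\label{sec-ker}
Unless stated otherwise, $n\geqslant2$ and $0<\alpha<2$. We write
\[s:=n-\alpha,\qquad a:=\alpha/2,\qquad U^\mu(x):=\int|x-y|^{-s}\,d\mu(y).\]
The letter $D$ denotes a convex domain other than $\R^n$, and $D^c:=\R^n\setminus D$. Let $\beta\mu$ be the $\alpha$-Riesz balayage of $\mu$ onto~$D^c$, and $\varepsilon_x$ the unit mass at~$x$. All points of $D^c$ are regular, so $\beta\varepsilon_x=\varepsilon_x$ for $x\in D^c$. The function
\[H_D(x,y):=U^{\beta\varepsilon_x}(y),\quad x,y\in\R^n,\]
is symmetric. The {\it $\alpha$-Green kernel\/} is
\[g_D(x,y)=g^\alpha_D(x,y):=|x-y|^{-s}-H_D(x,y),\quad x,y\in D,\]
extended by zero outside $D\times D$ (see \cite[Chapter~IV]{L} and~\cite{FZ}).

If $B=B(x_0,r)$ is an open ball and $x\in B$, the balayage of $\varepsilon_x$ onto $B^c$ has the density
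\begin{equation}\label{poisson}
P_B(x,z)=c_{n,\alpha}\Bigl(\frac{r^2-|x-x_0|^2}{|z-x_0|^2-r^2}\Bigr)^{a}|x-z|^{-n},\quad|z-x_0|>r.
\end{equation}
For $B\subset D$, sweeping first onto $B^c$ and using the symmetry of $H_D$ gives
\[H_D(x,y)=\iint P_B(x,z)P_B(y,w)H_D(z,w)\,dz\,dw,\quad x,y\in B.\]
Each $x$-derivative of $P_B(x,z)$ is bounded by a multiple of $P_B(x_0,z)$, locally uniformly in $x\in B$. Hence $H_D\in C^\infty(D\times D)$.

\subsection{The stable process.}
The facts in this subsection are standard; see~\cite{BG,BB}. Let $W$ be a standard Brownian motion in~$\R^n$, and let $S$ be an independent subordinator with $\EE e^{-\lambda S_t}=e^{-t\lambda^a}$. The potential density and the L\'evy density of $S$ are
\[\vartheta(T)=\frac{T^{a-1}}{\Gamma(a)}\quad\text{and}\quad\nu(T)=\frac{a\,T^{-1-a}}{\Gamma(1-a)}.\]
The process $X_t=X_0+W(2S_t)$ has generator $-(-\Delta)^{\alpha/2}$ and a radially decreasing transition density~$p_t$. Its L\'evy density is $j|z|^{-n-\alpha}$, where
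\begin{equation}\label{j}
j=j_{n,\alpha}=\frac{\alpha2^{\alpha-1}\Gamma((n+\alpha)/2)}{\pi^{n/2}\,\Gamma(1-a)}\to0\quad\text{as \ }\alpha\uparrow2.
\end{equation}

Let $\tau_V$ be the exit time of $X$ from an open set~$V$, let $p_t^V$ be the transition density of the process killed at~$\tau_V$, and put $G_V:=\int_0^\infty p^V_t\,dt$. Then $\beta\varepsilon_x$ is the law of $X_{\tau_D}$ under~$\PP_x$, and
\[G_{\R^n}(x,y)=A|x-y|^{-s},\qquad G_D=A\,g_D,\]
with the same constant $A=A_{n,\alpha}$. If $V\subset D$ is open, then
\begin{equation}\label{mean}
G_D(x,y)=\EE_x\,G_D(X_{\tau_V},y),\quad x\in V,\ y\in D\setminus\overline V.
\end{equation}
If $f\geqslant0$ and a Borel set $E$ is at positive distance from~$V$, the Ikeda--Watanabe formula~\cite{IW} states that
\begin{equation}\label{IW}
\EE_x\bigl[f(X_{\tau_V});\,X_{\tau_V}\in E\bigr]=j\int_VG_V(x,w)\int_E\frac{f(z)\,dz}{|w-z|^{n+\alpha}}\,dw.
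\end{equation}
Finally, $\int G_V(x,w)\,dw=\EE_x\tau_V$. For the unit ball $B$ in any dimension $n\geqslant1$ we have, by~\cite{Ge},
\begin{equation}\label{getoor}
\EE_x\tau_B=\frac{\Gamma(n/2)\,(1-|x|^2)^{a}}{2^\alpha\,\Gamma(1+a)\,\Gamma((n+\alpha)/2)}.
\end{equation}

\subsection{Convex condensers.}
A {\it convex condenser\/} is a pair $\mathbf A=(K,D^c)$, where $D$ is a bounded convex domain and $K\subset D$ is a compact convex set with interior points. Its {\it potential\/} $u_{\mathbf A}$ is the continuous solution of
\[(-\Delta)^{\alpha/2}u=0\ \text{ in }D\setminus K,\qquad u=1\ \text{ on }K,\qquad u=0\ \text{ on }D^c.\]
Equivalently, $u_{\mathbf A}(x)$ is the $\PP_x$-probability that $X$ visits $K$ before~$\tau_D$. There is a finite positive measure $\gamma\ne0$ on~$K$, the $\alpha$-Green equilibrium measure, such that
\begin{equation}\label{red}
u_{\mathbf A}=U^{\gamma-\beta\gamma}=\int g_D(\cdot,z)\,d\gamma(z).
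\end{equation}
For $n\geqslant3$ see \cite[Lemma~4.2 and Theorem~11.1]{DHSZ}, where $(\gamma-\beta\gamma)/\gamma(K)$ is identified as the signed measure of least Riesz energy with charges $\pm1$ on the plates.\footnote{Formula~\eqref{red}, including the case $n=2$, is also an instance of the representation of hitting probabilities in \cite[Chapter~VI, Section~4]{BG}.}

\subsection{Earlier convexity results.}
Let $\alpha=2$. Gabriel~\cite{Ga} and Lewis~\cite{Le} proved that the Green function of a convex domain and the potential of a convex condenser have convex superlevel sets; see also~\cite{Bo,CS}. The Robin function of a bounded convex domain is strictly convex. For $n=2$ this is due to Caffarelli and Friedman~\cite{CF} (see also~\cite{Gu}). For $n\geqslant3$ it follows from the strict concavity of the harmonic radius, proved by Cardaliaguet and Tahraoui~\cite{CT}.

For $\alpha<2$, Novaga and Ruffini~\cite{NR} proved the convexity of the superlevel sets when $\alpha=1$ and the outer plate is absent. They also obtained the Brunn--Minkowski inequality for the corresponding capacity, which Clark and Laugesen~\cite{CL} have recently extended to $\alpha<1$. When both plates are present, Jarohs, Kulczycki and Salani~\cite{JKS} showed that the superlevel sets are starshaped in a starshaped ring. Kulczycki~\cite{K} proved that the solution of $(-\Delta)^{1/2}u=1$ in a bounded convex planar domain, with zero exterior data, is concave there.

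\section{Three convexity problems}\label{sec-pr}

\begin{problem}\label{pr1}
Are the sets $\{u_{\mathbf A}\geqslant t\}$, $0<t<1$, convex for every convex condenser~$\mathbf A$?
\end{problem}

In view of~\eqref{red}, this is tied to the following question.

\begin{problem}\label{pr2}
Are the sets $\{g_D(\cdot,y)\geqslant t\}$, $t>0$, convex for every convex domain $D$ and every $y\in D$?
\end{problem}

To measure a failure of convexity, define the {\it defect\/} of a function $v:D\to(0,\infty]$ by
\[\dd(v):=\sup\frac{\min\{v(x^-),v(x^+)\}}{v(x^0)}.\]
The supremum is over all triples of points of $D$ at which $v$ is finite and such that $x^0$ lies on the segment $[x^-,x^+]$. If $\dd(v)>N\geqslant1$, then for some $t$ the convex hull of $\{v\geqslant t\}$ is not even contained in $\{v\geqslant t/N\}$.

The function $x\mapsto H_D(x,x)$ is the {\it $\alpha$-Robin function\/} of~$D$, and
\[r_D(x):=H_D(x,x)^{-1/s}\]
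is the {\it $\alpha$-harmonic radius}. If $K$ is a small ball centered at~$x$, the Green energy of any unit charge on $K$ equals its Riesz energy minus $H_D(x,x)+o(1)$. Thus the Robin function describes how the energy of the condenser depends on the position of a small plate. Its critical points also govern concentration in nearly critical fractional equations; see, e.g.,~\cite{DLS}.

\begin{problem}\label{pr3}
Is $r_D$ concave? If $D$ is bounded, is the critical point of the $\alpha$-Robin function unique?
\end{problem}

Section~\ref{sec-aux} contains the bridge representation of $g_D$ and the passage from Problem~\ref{pr2} to Problem~\ref{pr1}. The negative answers to these two problems are stated in Section~\ref{sec-neg}, and the positive answer to Problem~\ref{pr3} in Section~\ref{sec-pos}. The proofs occupy Sections~\ref{sec-high}--\ref{sec-robin}, and Section~\ref{sec-ex} gives examples.

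\section{Auxiliary results}\label{sec-aux}

Let $R_t$ be the closure of $\{S_r:0\leqslant r\leqslant t\}$. Put
\[\Phi(w):=\frac{\sin\pi a}{\pi}\int_0^w\xi^{a-1}(1-\xi)^{-a}\,d\xi,\quad0\leqslant w\leqslant1.\]
This function increases continuously from $0$ to~$1$. The random set in the next lemma is well known,\footnote{It is the zero set of a Bessel bridge of dimension $2-\alpha$; see Pitman and Yor~\cite{PY}. Formula~\eqref{gap} is a form of the generalized arcsine law.} but we include the short proof.

\begin{lemma}\label{lem-R}
There is a random compact set $R$ with $\{0,1\}\subset R\subset[0,1]$, whose law depends only on~$\alpha$, such that
\begin{equation}\label{R}
\int_0^\infty\EE\,f(S_t,R_t/S_t)\,dt=\int_0^\infty\EE\,f(T,R)\,\vartheta(T)\,dT
\end{equation}
for all measurable $f\geqslant0$. Moreover, for $0<t_1<t_2<1$,
\begin{equation}\label{gap}
\PP\bigl(R\cap(t_1,t_2)=\varnothing\bigr)=\Phi\Bigl(\frac{t_1(1-t_2)}{t_2(1-t_1)}\Bigr).
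\end{equation}
In particular, $R$ meets $(0,1)$ almost surely.
\end{lemma}

\begin{proof}
Define the law of $R$ by $\EE f(R):=\Gamma(1+a)\,\EE\bigl[S_1^{-a}f(R_1/S_1)\bigr]$. By scaling, $(S_t,R_t/S_t)$ has the law of $(t^{1/a}S_1,R_1/S_1)$. The substitution $T=t^{1/a}S_1$ then gives~\eqref{R}. Taking $f$ independent of the second variable shows that the law of $R$ has total mass one.

The set $R_t/S_t$ misses $(t_1,t_2)$ if and only if, by time~$t$, the subordinator jumps from some $\xi\leqslant t_1S_t$ to some $\zeta\geqslant t_2S_t$. There is at most one such jump. By the compensation formula, for $f\geqslant0$,
\[\int_0^\infty\EE\sum_{r\leqslant t,\ S_{r-}<S_r}f(S_{r-},S_r,S_t)\,dt=\iiint_{0<\xi<\zeta<T}f(\xi,\zeta,T)\,\vartheta(\xi)\nu(\zeta-\xi)\vartheta(T-\zeta)\,d\xi\,d\zeta\,dT.\]
Rescale $\xi$ and $\zeta$ by $T$ and compare with~\eqref{R}. The probability in~\eqref{gap} is then seen to equal
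\[\Gamma(a)\int_0^{t_1}\!\!\int_{t_2}^1\vartheta(\xi)\nu(\zeta-\xi)\vartheta(1-\zeta)\,d\zeta\,d\xi=\frac{\sin\pi a}{\pi}\int_0^{t_1}\Bigl(\frac{\xi(1-t_2)}{t_2-\xi}\Bigr)^a\frac{d\xi}{\xi(1-\xi)}.\]
The substitution $w=\xi(1-t_2)/\bigl(t_2(1-\xi)\bigr)$ gives~\eqref{gap}. For the last assertion, let $t_1\to0$ and $t_2\to1$.
\end{proof}

Let $b(t)$, $0\leqslant t\leqslant1$, be a standard Brownian bridge in $\R^n$ from $0$ to~$0$. Let $\chi>0$ be a random variable with density proportional to $w^{s-1}e^{-w^2/2}$. We take $R$, $b$ and $\chi$ independent. Given $x,y\in D$, call $\sigma\geqslant0$ {\it admissible\/} if
\[(1-t)x+ty+\sigma b(t)\in D\quad\text{for all \ }t\in R.\]
Since $D$ is open and convex and $R$ is compact, the admissible numbers form an interval $[0,\varrho_D(x,y))$, where $0<\varrho_D(x,y)\leqslant\infty$.

Let $D_\lambda:=(1-\lambda)D_0+\lambda D_1$, $0<\lambda<1$, and define $x_\lambda$ and $y_\lambda$ likewise from $x_i,y_i\in D_i$. Taking convex combinations of admissible numbers gives
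\begin{equation}\label{conc}
\varrho_{D_\lambda}(x_\lambda,y_\lambda)\geqslant(1-\lambda)\varrho_{D_0}(x_0,y_0)+\lambda\varrho_{D_1}(x_1,y_1).
\end{equation}
In particular, for each realization of $(R,b)$, the function $\varrho_D$ is concave on $D\times D$. It is therefore continuous or identically infinite.

\begin{lemma}\label{lem-rep}
For distinct $x,y\in D$,
\begin{align}
G_D(x,y)&=\int_0^\infty\vartheta(T)(4\pi T)^{-n/2}e^{-|x-y|^2/4T}\,\PP\bigl(\sqrt{2T}<\varrho_D(x,y)\bigr)\,dT,\label{rep1}\\
g_D(x,y)&=|x-y|^{-s}\,\PP\bigl(|x-y|/\chi<\varrho_D(x,y)\bigr).\label{rep2}
\end{align}
Furthermore, with $c_s:=2^{-s/2}/\Gamma(1+s/2)$,\footnote{The device of integrating out the size of a Brownian loop is familiar from worldline computations of Casimir energies; see~\cite{GLM}.}
\begin{equation}\label{rep3}
H_D(x,x)=c_s\,\EE\,\varrho_D(x,x)^{-s},\quad x\in D.
\end{equation}
\end{lemma}

\begin{proof}
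Start $X$ at $x$. By quasi-left-continuity, the exit times from an exhaustion of $D$ by relatively compact open sets increase to~$\tau_D$. So, almost surely, $t<\tau_D$ if and only if the closure $x+W(2R_t)$ of $\{X_r:r\leqslant t\}$ lies in~$D$.

Given $S$, the point $X_t$ has the density $(4\pi S_t)^{-n/2}e^{-|x-y|^2/4S_t}$. Given also $X_t=y$, the path $\theta\mapsto x+W(2S_t\theta)$, $0\leqslant\theta\leqslant1$, has the law of $(1-\theta)x+\theta y+\sqrt{2S_t}\,b(\theta)$. Integrating in $t$ and applying~\eqref{R}, we obtain~\eqref{rep1} for almost all~$y$.

Without the probability factor, the integral in~\eqref{rep1} is $A|x-y|^{-s}$. The substitution $w=|x-y|/\sqrt{2T}$ thus shows that \eqref{rep1} and~\eqref{rep2} are equivalent. Both sides of~\eqref{rep2} are continuous in $y\in D\setminus\{x\}$, because $1/\varrho_D$ is continuous and $\chi$ has a density. So both formulas hold everywhere.

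By~\eqref{rep2},
\[H_D(x,y)=|x-y|^{-s}\,\PP\bigl(\chi\leqslant|x-y|/\varrho_D(x,y)\bigr).\]
We have $w^{-s}\PP(\chi\leqslant w)\uparrow c_s$ as $w\downarrow0$, and $1/\varrho_D(x,y)\leqslant\max|b|/\dist([x,y],D^c)$. Now \eqref{rep3} follows by dominated convergence as $y\to x$.
\end{proof}

\begin{lemma}\label{lem-tr}
Let $N\geqslant1$.
\begin{itemize}
\item[\rm(a)] Suppose $\dd(g_D(\cdot,y))>N$. Then there is a bounded, smooth, strictly convex domain $D'\ni y$ with $\dd(g_{D'}(\cdot,y))>N$. For every sufficiently small closed ball $K$ centered at~$y$, the condenser $\mathbf A=(K,(D')^c)$ satisfies $\dd(u_{\mathbf A})>N$.
\item[\rm(b)] If a convex condenser with $\dd(u_{\mathbf A})>N$ exists in $\R^2$, then one exists, for the same~$\alpha$, in every dimension $n\geqslant2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix a triple $x^-,x^0,x^+\ne y$ for which the ratio defining the defect exceeds~$N$. Exhaust $D$ by increasing bounded, smooth, strictly convex domains~$D_k$. By compactness $\varrho_{D_k}\uparrow\varrho_D$, so $g_{D_k}\uparrow g_D$ by~\eqref{rep2}. Take $D'=D_k$ with $k$ large.

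By~\eqref{red}, $u_{\mathbf A}(x)/\gamma(K)$ is an average of $g_{D'}(x,\cdot)$ over~$K$. At each of the three points it tends to $g_{D'}(x,y)$ as $K$ shrinks to~$y$.

(b) Let $(K,D^c)$ be the planar condenser, and put $K_k:=K\times[-k,k]^{n-2}$ and $D_k:=D\times(-k-1,k+1)^{n-2}$. The projection of $X$ to $\R^2$ is the planar stable process, and paths are bounded on bounded time intervals. Hence the events that $X$ visits $K_k$ before $\tau_{D_k}$ increase to the event that the projection visits $K$ before leaving~$D$. The potentials at $(x,0)$ therefore tend to the planar potential at~$x$, and a large $k$ will do.
\end{proof}

\section{Nonconvex level sets of Green kernels and condenser potentials}\label{sec-neg}

The first theorem answers Problem~\ref{pr2} for every order~$\alpha$.

\begin{theorem}\label{th-high}
Let $0<\alpha<2$ and $N\geqslant1$. There is $n_0(\alpha,N)$ such that, for each $n\geqslant n_0(\alpha,N)$, some convex domain $D\subset\R^n$ and some $y\in D$ satisfy $\dd(g^\alpha_D(\cdot,y))>N$.
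\end{theorem}

For $N=1$ one may take a circular cone; see Example~\ref{ex-cone}. The second theorem applies in every dimension.

\begin{theorem}\label{th-slab}
Let $n\geqslant2$ and $D=\{x\in\R^n:|x_n|<1\}$. Then
\[\dd\bigl(g^\alpha_D(\cdot,0)\bigr)\to\infty\quad\text{as \ }\alpha\uparrow2.\]
\end{theorem}

Note that the defect equals $1$ at $\alpha=2$. The next theorem answers Problem~\ref{pr1}.

\begin{theorem}\label{th-ring}
For every $N\geqslant1$ there is $\alpha_0(N)<2$ such that a convex condenser $\mathbf A$ in $\R^n$ with $\dd(u_{\mathbf A})>N$ exists in each of the following cases:
\begin{itemize}
\item[\rm I.] $0<\alpha<2$ and $n\geqslant n_0(\alpha,N)$;
\item[\rm II.] $\alpha_0(N)<\alpha<2$ and $n\geqslant2$.
\end{itemize}
In Case~{\rm I}, and in Case~{\rm II} with $n=2$, the plate $K$ can be taken to be a ball and $D$ to be smooth and strictly convex.
\end{theorem}

Case~I follows from Theorem~\ref{th-high} and Lemma~\ref{lem-tr}(a). Case~II follows from Theorem~\ref{th-slab} with $n=2$ and both parts of that lemma.

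\begin{remark}
We do not compute $n_0$ or $\alpha_0$. Nor do we decide whether convexity holds in a fixed dimension when $\alpha$ is small enough. In particular, the case $n=2$, $\alpha=1$ is not covered.
\end{remark}

\section{Concavity of the $\alpha$-harmonic radius}\label{sec-pos}

Problem~\ref{pr3} has a positive answer for all values of the parameters.

\begin{theorem}\label{th-robin}
Let $n\geqslant2$ and $0<\alpha<2$.
\begin{itemize}
\item[\rm(a)] Let $0<\lambda<1$, and let $D_0$, $D_1$ and $D_\lambda=(1-\lambda)D_0+\lambda D_1$ be convex domains other than~$\R^n$. Then
\[r_{D_\lambda}\bigl((1-\lambda)x_0+\lambda x_1\bigr)\geqslant(1-\lambda)r_{D_0}(x_0)+\lambda r_{D_1}(x_1),\quad x_i\in D_i.\]
In particular, $r_D$ is concave for every convex domain $D\ne\R^n$.
\item[\rm(b)] If $D$ is bounded and convex, the Hessian of $r_D$ is negative definite throughout~$D$. The $\alpha$-Robin function has a positive definite Hessian throughout~$D$, and it has exactly one critical point.
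\end{itemize}
\end{theorem}

No smoothness of $\partial D$ is assumed. The exponent $1/s$ in the definition of $r_D$ is optimal; see Example~\ref{ex-half}.

\section{Proof of Theorem~\ref{th-high}}\label{sec-high}

In high dimensions the distance of the bridge from a coordinate axis is nearly deterministic. We choose a domain such that, after a small shift of its starting point, the bridge spends a whole interval of time outside. The probability in~\eqref{rep2} then drops abruptly, but by~\eqref{gap} it does not drop to zero.

Fix $\ell\geqslant1$ and $\lambda\in\R$, and put $\kappa:=n^{-1/3}$. The function
\[\varphi(q):=\max_{1\leqslant p\leqslant\ell}(2pq-p^2)=q^2-\dist(q,[1,\ell])^2,\quad q\geqslant0,\]
is convex, increasing and $2\ell$-Lipschitz, and $\varphi(0)=-1$. Write $z=(z_1,\bar z)\in\R\times\R^{n-1}$, and define
\begin{gather*}
D_n:=\Bigl\{z:\ z_1>\kappa^2\varphi\Bigl(\frac{|\bar z|}{\sqrt2\,\kappa}\Bigr)\Bigr\},\\
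y:=e_1+e_2,\qquad w_n:=\kappa^2(e_1-e_2)+\frac{2\lambda}{n}\,e_2.
\end{gather*}
The domain $D_n$ is convex. If $\eta>-1$ is fixed, then $D_n$ contains $y$ and $\eta w_n$ for all large~$n$.

\begin{lemma}\label{lem-lim}
For $\eta>-1$, $\eta\ne0$,
\[\lim_{n\to\infty}2^{s/2}g_{D_n}(\eta w_n,y)=e^{\lambda\eta}\,\Pi(\eta),\]
where $\Pi(\eta):=1$ if $\eta>0$, and
\[\Pi(\eta):=\Phi\Biggl(\biggl(\frac{1-\sqrt{|\eta|}}{\ell+\sqrt{|\eta|}}\biggr)^{2}\Biggr)\quad\text{if \ }-1<\eta<0.\]
\end{lemma}

\begin{proof}
Put $x:=\eta w_n$. Since $|x-y|^2=2-4\lambda\eta/n+O(n^{-4/3})$, we have $2^{s/2}|x-y|^{-s}\to e^{\lambda\eta}$. Set
\[\sigma:=|x-y|/\chi,\qquad\omega(t):=(1-t)x+ty+\sigma b(t).\]
By~\eqref{rep2}, it remains to show that $\PP(\omega(R)\subset D_n)\to\Pi(\eta)$. Below, limits of random quantities are taken in probability. Since $\chi^2$ has mean $s$ and variance~$2s$, we have $\tilde\sigma:=\sigma\sqrt{n-1}\to\sqrt2$.

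{\bf Step 1.} We claim that
\begin{equation}\label{lln}
\sup_{0\leqslant t\leqslant1}\frac{|\omega_1(t)-\kappa^2\eta-t|+\kappa\bigl||\bar\omega(t)|-\sqrt{2t}\,\bigr|}{\kappa^2+t}\to0.
\end{equation}
Realize the bridge as $b(t)=W(t)-tW(1)$. Then
\[\omega_1(t)-\kappa^2\eta-t=-t\kappa^2\eta-t\sigma W_1(1)+\sigma W_1(t).\]
The first two terms on the right are $t$ times a quantity tending to zero. By Brownian scaling, $\kappa\sup_{t\geqslant0}|W_1(t)|/(\kappa^2+t)$ has the law of the finite random variable $\sup_{t\geqslant0}|W_1(t)|/(1+t)$. As $\sigma/\kappa\to0$, the third term is also negligible.

Next,
\[|\bar\omega(t)-\sigma\overline W(t)|\leqslant|\bar x|+t+t\sigma|\overline W(1)|.\]
Here $|\bar x|=O(\kappa^2)$ and $\sigma|\overline W(1)|\to\sqrt2$. Since $\kappa\to0$, we may replace $\bar\omega$ by $\sigma\overline W$ in~\eqref{lln}. With the martingale $M(t):=|\overline W(t)|^2/(n-1)-t$, we have
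\[\bigl|\sigma|\overline W(t)|-\sqrt{2t}\,\bigr|\leqslant\tilde\sigma\sqrt{|M(t)|}+|\tilde\sigma-\sqrt2|\sqrt t.\]
The last term is negligible because $2\kappa\sqrt t\leqslant\kappa^2+t$.

By scaling, $\sup_{t\geqslant0}\kappa^2|M(t)|/(\kappa^2+t)^2$ has the law of $\sup_{t\geqslant0}|M(t)|/(1+t)^2$. Since $\EE M(t)^2=2t^2/(n-1)$, Doob's inequality gives
\[\EE\sup_{t\geqslant0}\frac{|M(t)|}{(1+t)^2}\leqslant\sum_{k\geqslant0}4^{1-k}\,\EE\sup_{t\leqslant2^k}|M(t)|\leqslant16\sqrt{\frac2{n-1}}.\]
This proves~\eqref{lln}.

{\bf Step 2.} The point $\omega(t)$ lies in $D_n$ if and only if
\[\psi_n(t):=\frac{\omega_1(t)-\kappa^2\varphi\bigl(|\bar\omega(t)|/(\sqrt2\,\kappa)\bigr)}{\kappa^2+t}>0.\]
By~\eqref{lln} and the Lipschitz property of~$\varphi$,
\[\sup_{0\leqslant t\leqslant1}\bigl|\psi_n(t)-\psi(\sqrt t/\kappa)\bigr|\to0,\quad\text{where \ }\psi(q):=\frac{\eta+\dist(q,[1,\ell])^2}{1+q^2}.\]
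The function $\psi$ is continuous on $[0,\infty)$ and tends to $1$ at infinity. If $\eta>0$, then $\inf\psi>0$. The whole path then lies in $D_n$ with probability tending to one.

If $-1<\eta<0$, put $q_-:=1-\sqrt{|\eta|}$ and $q_+:=\ell+\sqrt{|\eta|}$. Then $\psi<0$ on $(q_-,q_+)$ and $\psi>0$ off $[q_-,q_+]$. Fix a small $\delta>0$. With probability tending to one,
\[\bigl(\kappa^2(q_-+\delta)^2,\kappa^2(q_+-\delta)^2\bigr)\subset\{t:\omega(t)\notin D_n\}\subset\bigl(\kappa^2(q_--\delta)^2,\kappa^2(q_++\delta)^2\bigr).\]
Apply~\eqref{gap} to these two intervals, let $n\to\infty$, and then let $\delta\to0$. We obtain $\PP(\omega(R)\subset D_n)\to\Phi(q_-^2/q_+^2)$.
\end{proof}

To finish the proof of the theorem, choose $\ell$ so that $\Phi(\ell^{-2})<1/(4N)$. The function $\Pi$ does not depend on~$\lambda$, so we may take $\lambda:=2\log\Pi(-1/2)$. Then choose $\delta\in(0,1/2)$ with $e^{|\lambda|\delta}<2$. At $\eta=-1/2$, $-\delta$ and $\delta$, the limits in Lemma~\ref{lem-lim} are, respectively,
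\[1,\qquad e^{-\lambda\delta}\Pi(-\delta)\leqslant2\Phi(\ell^{-2})<\frac1{2N},\qquad e^{\lambda\delta}>\frac12.\]
The three points $\eta w_n$ lie on a line in this order. Hence $\dd(g_{D_n}(\cdot,y))>N$ for all large~$n$.\qed

\section{Proof of Theorem~\ref{th-slab}}\label{sec-slab}

When $\alpha$ is close to~$2$, the Green function of the slab first decays rapidly and then follows a power law with the small coefficient~$j$.\footnote{A similar crossover is known for the stable densities themselves; see~\cite{NS}.} We find a nonconvex level set at the transition between the two regimes.

Throughout this section $1\leqslant\alpha<2$ and $m:=n+\alpha$. The letters $c$ and $C$, with or without indices, denote positive constants that depend on $n$ only. Write $x=(x',x_n)$, $\tau:=\tau_D$, and
\[v(x):=G_D(x,0),\qquad F(L):=v(Le_1).\]

{\bf Step 1.} We collect some bounds that are uniform in~$\alpha$. The last coordinate of $X$ is the one-dimensional stable process, so~\eqref{getoor} gives
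\begin{equation}\label{tau}
\EE_x\tau=\frac{(1-x_n^2)^a}{\Gamma(1+\alpha)}\leqslant(1-x_n^2)^{1/2}\leqslant1.
\end{equation}
Thus $\int v\leqslant1$. Also $\PP_x(\tau>2)\leqslant1/2$ for all~$x$, and so $\PP_x(\tau>t)\leqslant2^{1-t/2}$ by the Markov property.

For $y=0$, the event in~\eqref{rep1} is that $|(1-t)x_n+\sqrt{2T}\,b_n(t)|<1$ for all $t\in R$. Its probability does not depend on~$x'$. It is largest at $x_n=0$, by Anderson's inequality~\cite{An}: a symmetric convex set has at least as much centered Gaussian measure as any of its translates. Therefore
\begin{equation}\label{mono}
v(x)\leqslant F(L)\quad\text{if \ }|x'|\geqslant L.
\end{equation}
Replacing $R$ by $[0,1]$ in this event, and integrating in~\eqref{rep1} over $1\leqslant T\leqslant2$ only, we also get
\begin{equation}\label{v0}
v\geqslant v_0>0\quad\text{in \ }D,
\end{equation}
with a function $v_0$ that does not depend on~$\alpha$.

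If $Y$ is a standard Gaussian vector, then
\[\EE_0\,e^{-|X_t|^2/2r^2}=\EE\,e^{-t|Y|^\alpha/r^\alpha}\geqslant1-(n+1)\,t\,r^{-\alpha}.\]
Together with L\'evy's maximal inequality, this yields
\begin{equation}\label{tail}
\PP_0\Bigl(\sup_{t'\leqslant t}|X_{t'}|\geqslant r\Bigr)\leqslant Ctr^{-\alpha}.
\end{equation}
As $p_t$ is radially decreasing, it follows that $p_t(z)\leqslant Ct|z|^{-m}$. In the integral $p^D_{2t}(x,0)=\int p^D_t(x,z)p^D_t(z,0)\,dz$, one of $|z|$ and $|x-z|$ is at least $|x|/2$. Hence
\[p^D_{2t}(x,0)\leqslant Ct|x|^{-m}\bigl(\PP_x(\tau>t)+\PP_0(\tau>t)\bigr),\]
and integration in $t$ gives
\begin{equation}\label{apriori}
v(x)\leqslant C|x|^{-m}.
\end{equation}

{\bf Step 2.} We show that for $L\geqslant3$ and $k\in\mathbb N$,
\begin{equation}\label{lower}
F(2L)\geqslant c_1\,jL^{-m},\qquad v\bigl(Le_1+(1-2^{-k})e_n\bigr)\geqslant c_2^k\,F(L).
\end{equation}
For the first inequality, apply \eqref{mean} and~\eqref{IW} with $V=B(2Le_1,1)$ and $E=B(0,1)$. They give
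\[F(2L)\geqslant j\,(3L)^{-m}\,\EE_0\tau_{B(0,1)}\int_Ev,\]
and it remains to use \eqref{getoor} and~\eqref{v0}.

For the second, put $z_i:=Le_1+(1-2^{-i})e_n$, $i\geqslant0$. The ball $B=B(z_i,2^{-i})$ lies in~$D$, and $|z_{i+1}-z_i|$ is half its radius. By~\eqref{poisson},
\[P_B(z_{i+1},\cdot)\geqslant\tfrac34\bigl(\tfrac23\bigr)^nP_B(z_i,\cdot).\]
Hence $v(z_{i+1})\geqslant c_2v(z_i)$ by~\eqref{mean}.

{\bf Step 3.} Let $L\geqslant3$ and $M\geqslant1$. We show that for $x\in D$ with $|x'|\geqslant L+1+M$,
\begin{equation}\label{upper}
v(x)\leqslant C_1\Bigl(M^{-1/2}F(L)+(1-|x_n|)^{1/2}\,jL^{-m}\Bigr).
\end{equation}
Apply~\eqref{mean} with $V:=\{z\in D:|z'|>L+1\}$. Only exit points in $D\setminus V$ contribute. We split this set into $E:=\{z\in D:|z'|\leqslant L\}$ and the remainder.

On the remainder, $v\leqslant F(L)$ by~\eqref{mono}. To get there, the process must travel a distance at least $M$ before time~$\tau$. By \eqref{tau} and~\eqref{tail}, this has probability at most
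\[\PP_x\bigl(\tau>M^{1/2}\bigr)+CM^{1/2}M^{-\alpha}\leqslant CM^{-1/2}.\]
This gives the first term in~\eqref{upper}.

By~\eqref{IW}, the contribution of $E$ is at most
\[j\,\EE_x\tau\,\sup_{w\in V}\int_E|w-z|^{-m}v(z)\,dz.\]
Where $|z'|\leqslant L/2$, we use $|w-z|\geqslant L/2$ and $\int v\leqslant1$. On the rest of~$E$, we use~\eqref{apriori} and $|w-z|\geqslant1$. Both parts of the integral are at most $CL^{-m}$. In view of~\eqref{tau}, this gives the second term.

{\bf Step 4.} Put $f(L):=L^mF(L)/j$. For fixed~$\alpha$, this function is continuous, and it is bounded by~\eqref{apriori}. Taking $x=2Le_1$ and $M=L-1$ in~\eqref{upper}, we get
\begin{equation}\label{limsup}
\limsup_{L\to\infty}f(L)\leqslant2^{n+2}C_1.
\end{equation}

Given $N\geqslant1$, choose in turn $k\in\mathbb N$, $\Lambda>2^{n+2}C_1$ and $M\geqslant1$ so that
\[C_1\,2^{(1-k)/2}<\frac{c_1}{2N},\qquad c_2^k\Lambda\geqslant c_1,\qquad C_1\Lambda M^{-1/2}<\frac{c_1}{2N}.\]
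Set $L_0:=2^k(M+1)$. None of these numbers depends on~$\alpha$. By \eqref{v0} and~\eqref{j}, for all $\alpha$ close enough to~$2$,
\[f(L_0)\geqslant v_0(L_0e_1)/j>\Lambda.\]
For such $\alpha$, \eqref{limsup} provides $L>L_0$ with $f(L)=\Lambda$. Define
\[x^-:=Le_1+(1-2^{-k})e_n,\qquad x^+:=2Le_1,\qquad x^0:=(1-2^{-k})x^-+2^{-k}x^+.\]

By~\eqref{lower}, both $v(x^-)$ and $v(x^+)$ are at least $c_1jL^{-m}$. On the other hand,
\[x^0_1=L+2^{-k}L\geqslant L+1+M\quad\text{and}\quad1-|x^0_n|\leqslant2^{1-k},\]
so~\eqref{upper} gives $v(x^0)<c_1jL^{-m}/N$. Since $v$ is a constant multiple of $g_D(\cdot,0)$, the defect of the latter exceeds~$N$.\qed

\section{Proof of Theorem~\ref{th-robin}}\label{sec-robin}

Write $Z:=b(R)$. This is a random compact set containing~$0$, and
\[\varrho_D(x):=\varrho_D(x,x)=\sup\{\sigma\geqslant0:\ x+\sigma Z\subset D\}.\]
The domain $D$ lies in a half-space whose boundary is at distance $d(x):=\dist(x,D^c)$ from~$x$. By~\eqref{rep3} and the rotation invariance of~$b$,
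\begin{equation}\label{blow}
H_D(x,x)\geqslant c_s\,d(x)^{-s}\,\EE\Bigl(\max_{t\in R}b_1(t)\Bigr)^s.
\end{equation}
The last expectation is positive, because $R$ meets $(0,1)$. Thus $0<r_D<\infty$, and $r_D(x)\to0$ as $d(x)\to0$.

\subsection{Proof of (a).}
Put $r_i:=r_{D_i}(x_i)$, $r:=(1-\lambda)r_0+\lambda r_1$ and $\theta:=\lambda r_1/r$. By~\eqref{conc},
\[\frac{\varrho_{D_\lambda}(x_\lambda)}r\geqslant(1-\theta)\frac{\varrho_{D_0}(x_0)}{r_0}+\theta\,\frac{\varrho_{D_1}(x_1)}{r_1}.\]
Apply the decreasing convex function $t\mapsto c_st^{-s}$ and take expectations. By~\eqref{rep3},
\[r^sH_{D_\lambda}(x_\lambda,x_\lambda)\leqslant(1-\theta)+\theta=1,\]
that is, $r_{D_\lambda}(x_\lambda)\geqslant r$.\qed

\subsection{Proof of (b).}
Since $D$ is bounded and $Z\ne\{0\}$ almost surely, $\varrho_D$ is almost surely finite. Fix $x\in D$ and a unit vector~$e$, and write $d:=d(x)$. Let $\xi$ be the right derivative of $\log\varrho_D(x+te)$ at $t=0$. By concavity,
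\begin{equation}\label{tangent}
0<\varrho_D(x+te)\leqslant\varrho_D(x)(1+t\xi),\quad|t|<d.
\end{equation}
In particular, $|\xi|\leqslant1/d$.

Let $\widetilde\EE$ and $\widetilde{\operatorname{Var}}$ denote the mean and the variance for the probability measure whose density with respect to $\PP$ is proportional to $\varrho_D(x)^{-s}$. By \eqref{rep3} and~\eqref{tangent},
\[\frac{r_D(x+te)}{r_D(x)}\leqslant\bigl(\widetilde\EE(1+t\xi)^{-s}\bigr)^{-1/s}=1+t\,\widetilde\EE\xi-\frac{s+1}2\,t^2\,\widetilde{\operatorname{Var}}\,\xi+O(|t|^3).\]
The function $r_D$ is smooth by Section~\ref{sec-ker}. Adding the inequalities for $t$ and $-t$, we obtain
\begin{equation}\label{hess}
\partial_e^2r_D(x)\leqslant-(s+1)\,r_D(x)\,\widetilde{\operatorname{Var}}\,\xi.
\end{equation}
To see that the variance is positive, it suffices to show that $\xi$ takes each sign with positive probability.

Let $\Omega_\delta$ be the event that $Z$ lies within distance $\delta$ of the segment $[0,e]$ and contains a point within distance $\delta$ of~$e$. This event has positive probability. Indeed, given~$R$, pick $t_0\in R\cap(0,1)$. With positive probability, $b$ is uniformly within $\delta$ of the piecewise linear path that takes the values $0,e,0$ at the times $0,t_0,1$.

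For $z\in D$, let $l(z)<\infty$ be the distance from $z$ to $\partial D$ in the direction~$e$. If $\sigma<l(z)$, then $z+\sigma[0,e]$ is a compact subset of~$D$. If $\sigma>l(z)$, then $z+\sigma e\notin\overline D$. Hence, for each fixed~$z$,
\[\sup_{\Omega_\delta}|\varrho_D(z)-l(z)|\to0\quad\text{as \ }\delta\to0.\]
Now $l(x-de/2)=l(x)+d/2$. So for small $\delta$ we have $\varrho_D(x-de/2)>\varrho_D(x)$ on~$\Omega_\delta$, and \eqref{tangent} forces $\xi<0$ there. The same argument with the segment $[0,-e]$ gives $\varrho_D(x+de/2)>\varrho_D(x)$, hence $\xi>0$, on an event of positive probability.

By~\eqref{hess}, the Hessian of $r_D$ is negative definite. Consequently the Hessian of the Robin function $r_D^{-s}$ is positive definite, and there is at most one critical point. By~\eqref{blow}, the Robin function attains its minimum in~$D$, so there is exactly one.\qed

\section{Examples}\label{sec-ex}

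\begin{exm}\label{ex-cone}
Fix $\alpha\in(0,2)$, and take $\ell=1$ and $\lambda=2\log\Pi(-1/2)$ in Section~\ref{sec-high}. Then $D_n$ is the circular cone
\[\bigl\{z:\ z_1+n^{-2/3}>\sqrt2\,n^{-1/3}|\bar z|\bigr\}.\]
The integrand defining $\Phi$ is at least~$1$, so
\[\Pi(-\delta)\leqslant\Phi(1-\sqrt\delta)\leqslant1-\frac{\sin\pi a}{\pi}\sqrt\delta.\]
Choose $\delta\in(0,1/2)$ so small that $e^{-\lambda\delta}\Pi(-\delta)<1$. Then choose $\delta'>0$ so small that $e^{\lambda\delta'}>e^{-\lambda\delta}\Pi(-\delta)$. Lemma~\ref{lem-lim}, applied at $\eta=-1/2$, $-\delta$ and~$\delta'$, shows that $g_{D_n}(\cdot,e_1+e_2)$ has a nonconvex superlevel set for all large~$n$.
\end{exm}

\begin{exm}
Let $n=2$, and let $\alpha$ be so close to $2$ that the defect in Theorem~\ref{th-slab} exceeds~$1$. The ellipses $D_k=\{x_1^2/k^2+x_2^2<1\}$ increase to the strip. By the proof of Lemma~\ref{lem-tr}(a), a long ellipse and a small concentric disk form a ring whose potential has a nonconvex superlevel set. Nevertheless, by Theorem~\ref{th-robin} and symmetry, the Robin function of the same ellipse is strictly convex, and the center is its only critical point.
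\end{exm}

\begin{exm}\label{ex-half}
For the half-space $D=\{x_1>0\}$, equality holds in~\eqref{blow}. Thus $r_D$ is a multiple of~$x_1$, and $H_D(x,x)^{-q}$ is not concave for any $q>1/s$. The exponent in Theorem~\ref{th-robin}(a) therefore cannot be increased, and the boundedness assumption cannot be dropped from Theorem~\ref{th-robin}(b).
\end{exm}

\begin{thebibliography}{99}

\bibitem{An} T.~W. Anderson, {\it The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities}, Proc. Amer. Math. Soc. {\bf6} (1955), 170--176.

\bibitem{BG} R.~M. Blumenthal, R.~K. Getoor, {\it Markov Processes and Potential Theory}, Academic Press, New York, 1968.

\bibitem{BB} K. Bogdan, T. Byczkowski, T. Kulczycki, M. Ryznar, R. Song, Z. Vondra\v cek, {\it Potential Analysis of Stable Processes and its Extensions}, Lecture Notes in Math. {\bf1980}, Springer, Berlin, 2009.

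\bibitem{Bo} C. Borell, {\it Hitting probabilities of killed Brownian motion: a study on geometric regularity}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf17} (1984), 451--467.

\bibitem{CF} L.~A. Caffarelli, A. Friedman, {\it Convexity of solutions of semilinear elliptic equations}, Duke Math. J. {\bf52} (1985), 431--456.

\bibitem{CS} L.~A. Caffarelli, J. Spruck, {\it Convexity properties of solutions to some classical variational problems}, Comm. Partial Differential Equations {\bf7} (1982), 1337--1379.

\bibitem{CT} P. Cardaliaguet, R. Tahraoui, {\it On the strict concavity of the harmonic radius in dimension $N\geqslant3$}, J. Math. Pures Appl. {\bf81} (2002), 223--240.

\bibitem{CL} C. Clark, R.~S. Laugesen, {\it Brunn--Minkowski inequalities for Riesz capacity in all dimensions}, arXiv:2611.19258 (2026).

\bibitem{DLS} J. D\'avila, L. L\'opez R\'{\i}os, Y. Sire, {\it Bubbling solutions for nonlocal elliptic problems}, Rev. Mat. Iberoam. {\bf33} (2017), 509--546.

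\bibitem{DHSZ} P.~D. Dragnev, D.~P. Hardin, E.~B. Saff, N. Zorii, {\it Minimum Riesz energy problems for a condenser with ``touching plates''}, arXiv:1504.03805 (version of April 2015).

\bibitem{FZ} B. Fuglede, N. Zorii, {\it Balayage for Riesz kernels with application to potential theory for the associated Green kernels}, arXiv:1610.00268 (2016).

\bibitem{Ga} R.~M. Gabriel, {\it A result concerning convex level surfaces of $3$-dimensional harmonic functions}, J. London Math. Soc. {\bf32} (1957), 286--294.

\bibitem{Ge} R.~K. Getoor, {\it First passage times for symmetric stable processes in space}, Trans. Amer. Math. Soc. {\bf101} (1961), 75--90.

\bibitem{GLM} H. Gies, K. Langfeld, L. Moyaerts, {\it Casimir effect on the worldline}, J. High Energy Phys. (2003), no.~6, 018.

\bibitem{Gu} B. Gustafsson, {\it On the convexity of a solution of Liouville's equation}, Duke Math. J. {\bf60} (1990), 303--311.

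\bibitem{IW} N. Ikeda, S. Watanabe, {\it On some relations between the harmonic measure and the L\'evy measure for a certain class of Markov processes}, J. Math. Kyoto Univ. {\bf2} (1962), 79--95.

\bibitem{JKS} S. Jarohs, T. Kulczycki, P. Salani, {\it Starshape of the superlevel sets of solutions to equations involving the fractional Laplacian in starshaped rings}, Math. Nachr. {\bf292} (2019), 1008--1021.

\bibitem{K} T. Kulczycki, {\it On concavity of solutions of the Dirichlet problem for the equation $(-\Delta)^{1/2}\varphi=1$ in convex planar regions}, J. Eur. Math. Soc. {\bf19} (2017), 1361--1420.

\bibitem{L} N.~S. Landkof, {\it Foundations of Modern Potential Theory}, Springer, Berlin, 1972.

\bibitem{Le} J.~L. Lewis, {\it Capacitary functions in convex rings}, Arch. Rational Mech. Anal. {\bf66} (1977), 201--224.

\bibitem{NS} A.~V. Nagaev, S.~M. Shkol'nik, {\it Some properties of symmetric stable distributions close to the normal distribution}, Theory Probab. Appl. {\bf33} (1989), 139--144.

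\bibitem{NR} M. Novaga, B. Ruffini, {\it Brunn--Minkowski inequality for the $1$-Riesz capacity and level set convexity for the $1/2$-Laplacian}, J. Convex Anal. {\bf22} (2015), 1125--1134.

\bibitem{PY} J. Pitman, M. Yor, {\it The two-parameter Poisson--Dirichlet distribution derived from a stable subordinator}, Ann. Probab. {\bf25} (1997), 855--900.

\end{thebibliography}
\end{document}
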